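\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mbg}{\mathbb{G}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\ra}{\mathscr{A}}
\newcommand{\rc}{\mathscr{C}}
\newcommand{\rn}{\mathscr{N}}
\newcommand{\rw}{\mathscr{W}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\nm}[1]{\|#1\|_{\circ}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
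\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\begin{document}

\title[Isomorphisms of Weyl algebras]
{On the isomorphisms of the Weyl $C^*$-algebra\\
of a symplectic space and nuclear algebras\\
not isomorphic to their opposites}
\author{Claude}
\date{Autonomous unpublished manuscript}


\thanks{\emph{Key words and phrases:} canonical commutation relations,
Weyl algebra, isomorphism problem, opposite algebra, hyperfinite factor.}

\begin{abstract}
We show that the Weyl $C^*$-algebra of an arbitrary real symplectic
space determines this space up to a symplectic isomorphism. In
particular it determines the number of degrees of freedom. Each
isomorphism of Weyl algebras is given by a symplectic map, a character
and a norm continuous cocycle. The factor generated in the tracial
representation still determines the dimension. As an application we
construct, in ZFC, a simple nuclear $C^*$-algebra and a hyperfinite
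II$_1$ factor which are not isomorphic to their opposites.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Weyl algebra $\rw(\Xi)$ of a real symplectic space $\Xi$ is the
$C^*$-algebra generated by the canonical commutation relations in
exponential form. Since the work of J.~Manuceau \cite{Man} and
J.~Slawny \cite{Sla} it has been the standard algebra of observables of
a bosonic system \cite[\S5.2]{BR}. The isomorphism problem asks how much
of $\Xi$ can be recovered from the $C^*$-algebra alone. We know of no
earlier result which separates $\rw(\R^2)$ from $\rw(\R^4)$. Both are
simple and nuclear and have one tracial state. By G.~Elliott's
computation \cite{Ell} their $K$-groups depend only on the additive
group of $\Xi$, and the groups $\R^2$ and $\R^4$ are isomorphic.

More is known about a second algebra attached to $\Xi$, the field
algebra of D.~Kastler \cite{Kas}, or resolvent algebra of D.~Buchholz
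and H.~Grundling \cite{BG}. If $\Xi$ is finite dimensional, Buchholz
\cite{Bu} recovers its dimension from chains of primitive ideals.
V.~Georgescu and A.~Iftimovici \cite{GI} analyse the field algebra
through the lattice of subspaces of $\Xi$. A subspace gives a subalgebra
and a projection onto it, the projections are computed by translations
at infinity, and this determines the relative commutants. Similar
structures exist in the Weyl algebra, where there are no ideals to count, and we
solve the isomorphism problem for all $\Xi$.

The solution also settles a problem about opposite algebras. A.~Connes
\cite{Co1} found a II$_1$ factor which is not isomorphic to its
opposite. Simple separable $C^*$-algebras with this property were
constructed by N.~C.~Phillips \cite{Ph}, and exact ones by Phillips and
M.~G.~Viola \cite{PV}. None of these is amenable. I.~Farah and
I.~Hirshberg obtained a simple nuclear example \cite{FH1} and a
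hyperfinite II$_1$ factor \cite{FH2}, both non-separable. They assume
Jensen's diamond principle, which is not provable in ZFC, so their work
leaves open whether such algebras exist outright. We show that they do.

Notations are fixed in \S\ref{ss:not}, the results are stated in
\S\ref{ss:iso} and \S\ref{ss:opp}, and \S\ref{ss:meth} describes the
method and its sources.

\subsection{}\label{ss:not}

Isomorphisms of algebras are $*$-isomorphisms and $\simeq$ means
``isomorphic''. We write $U(\rc)$ for the unitary group of $\rc$, $\T$
for $U(\C)$, and $\Ad u$ for the map $T\mapsto uTu^*$.

A \emph{symplectic space} is a real vector space $\Xi\neq0$ with a
non-degenerate anti-symmetric bilinear form $\sigma$. It may have any
dimension and carries no topology. Let $\mbg(\Xi)$ be the set of its
finite dimensional subspaces. For functions on $\Xi$, \emph{continuity
and limits as $\xi\to0$ are understood on each $F\in\mbg(\Xi)$}. For
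$E\subset\Xi$ we set
$E^\sigma\doteq\{\eta\mid\sigma(\xi,\eta)=0\ \forall\xi\in E\}$, and
$\xi^\sigma\doteq\{\xi\}^\sigma$. A \emph{character} of an abelian group
is a homomorphism into $\T$, continuous or not.

The \emph{Weyl algebra} $\rw(\Xi)=\rw(\Xi,\sigma)$ is generated by
unitaries $W(\xi)$, $\xi\in\Xi$, such that
\begin{equation}\label{eq:ccr}
W(\xi+\eta)=\e^{\frac{\rmi}{2}\sigma(\xi,\eta)}W(\xi)W(\eta).
\end{equation}
It is simple, and any two families satisfying \eqref{eq:ccr} generate
canonically isomorphic $C^*$-algebras \cite[Th.\ 5.2.8]{BR}. So we may
realize it on $\ell^2(\Xi)$ by
$W(\xi)\delta_\eta=\e^{-\frac{\rmi}{2}\sigma(\xi,\eta)}\delta_{\xi+\eta}$.
Let $\rn(\Xi)$ be its weak closure there. The vector $\delta_0$ defines
a faithful normal tracial state $\tau$ on $\rn(\Xi)$, and
$\tau(W(\xi))=0$ if $\xi\neq0$.

If $\chi$ is a character of $\Xi$, conjugation with the operator of
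multiplication by $\chi$ gives a trace preserving automorphism
$\gamma_\chi$ of both algebras. The \emph{translations} are the
automorphisms $\alpha_\xi\doteq\Ad W(\xi)$. They form an action of $\Xi$
and
\begin{equation}\label{eq:alpha}
\gamma_\chi(W(\eta))=\chi(\eta)W(\eta),\qquad
\alpha_\xi(W(\eta))=\e^{\rmi\sigma(\eta,\xi)}W(\eta).
\end{equation}
The second relation shows that $\tau$ is the only tracial state of
$\rw(\Xi)$. Objects attached to a second symplectic space
$(\Xi',\sigma')$ carry a prime.

\subsection{}\label{ss:iso}

Our main result is the following.

\begin{theorem}\label{th:class}
$\rw(\Xi)\simeq\rw(\Xi')$ if and only if $\Xi$ and $\Xi'$ are
symplectically isomorphic. In particular
$\rw(\R^{2n})\simeq\rw(\R^{2m})$ only if $n=m$.
\end{theorem}

The ``if'' part is the uniqueness statement recalled above. The converse
is contained in the next theorem, proved in \S\ref{ss:sympl}.

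\begin{theorem}\label{th:main}
Let $\Phi:\rw(\Xi)\to\rw(\Xi')$ be an isomorphism. Then there are a
symplectic isomorphism $S:\Xi\to\Xi'$, a character $\chi$ of $\Xi$, and
a norm continuous map $b:\Xi\to U(\rw(\Xi'))$ such that for all
$\xi,\eta\in\Xi$
\begin{equation}\label{eq:main}
\Phi(W(\xi))=\chi(\xi)\,b(\xi)\,W'(S\xi),\qquad
b(\xi+\eta)=b(\xi)\,\alpha'_{S\xi}(b(\eta)).
\end{equation}
The map $S$ is uniquely determined by $\Phi$.
\end{theorem}

No continuity is assumed here, although $\xi\mapsto W(\xi)$ is nowhere
norm continuous. The cocycle $b$ cannot in general be removed by an
inner automorphism (Example \ref{ex:cocycle}). The next two corollaries
are proved in \S\ref{ss:cons}.

\begin{corollary}\label{co:spatial}
Let $\Xi$ be finite dimensional and let $\rw(\Xi)$ act in the
Schr\"odinger representation. Then each automorphism of $\rw(\Xi)$ is of
the form $\Ad U\circ\gamma_\chi$, with $U$ a unitary operator and $\chi$
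a character.
\end{corollary}

\begin{corollary}\label{co:frechet}
If $\Xi,\Xi'$ are Fr\'echet spaces and $\sigma,\sigma'$ are continuous
for their topologies, then $S$ is a homeomorphism. For example, the Weyl
algebras over $L^2(\R^d)$ and over the Schwartz space
$\mathcal S(\R^d)$, both equipped with the imaginary part of the scalar
product, are not isomorphic.
\end{corollary}

Most of the argument also works for the weak closures, and gives
(\S\ref{ss:lin} and \S\ref{ss:amen}):

\begin{theorem}\label{th:factor}
$\rn(\Xi)$ is a hyperfinite {\rm II}$_1$ factor. If
$\rn(\Xi)\simeq\rn(\Xi')$ then $\dim\Xi=\dim\Xi'$. In particular the
factors $\rn(\R^{2n})$ are pairwise non-isomorphic.
\end{theorem}

Hyperfinite means that each finite subset can be approximated in the
trace norm by elements of a finite dimensional subalgebra. These factors
do not have separable predual.

\subsection{}\label{ss:opp}

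The \emph{opposite} $\rc^{\rm op}$ of an algebra $\rc$ is obtained by
reversing the product. Let $\omega_1$ be the first uncountable ordinal
and let $\Omega$ be the real vector space with basis
$\{e_i\}_{i<\omega_1}$ and with the anti-symmetric form given by
\begin{equation}\label{eq:omega}
\sigma(e_i,e_j)=1\quad\text{if } i<j .
\end{equation}

\begin{theorem}\label{th:opp}
$\Omega$ is a symplectic space. The simple, unital, nuclear
$C^*$-algebra $\rw(\Omega)$ and the hyperfinite {\rm II}$_1$ factor
$\rn(\Omega)$ are not isomorphic to their opposites.
\end{theorem}

The proof, in Section \ref{s:opp}, uses only ZFC. Both algebras have
density character $2^{\aleph_0}$, in the norm and in the trace norm
respectively. Under the diamond principle this is $\aleph_1$, as in
\cite{FH1,FH2}. We do not claim the further rigidity properties of the
factor in \cite{FH2}, and our method says nothing about separable
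nuclear algebras.

\subsection{}\label{ss:meth}

Section \ref{s:weyl} resembles the scheme of \cite{GI}, with two differences.
The limit of the translations at infinity becomes a mean, so the
projections are conditional expectations and no longer morphisms. The
finite dimensional real subspaces are replaced by countable rational
ones, because a suitable pair of these is matched by any given
isomorphism.

The commutant theorem then shows that a unitary which normalizes the
corresponding subalgebra acts on it as a translation followed by an
inner automorphism. On this separable subalgebra the translations depend
continuously on $\xi$. The open mapping theorem turns this into the
decisive estimate: for small $\xi$ the unitary $\Phi(W(\xi))$ is close
to a multiple of a single Weyl operator (Proposition \ref{pr:key}).

Some of the tools are borrowed. Matching separable subalgebras by a
back-and-forth argument, and encoding an uncountable order in
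commutation relations, are familiar from the work of Farah and
T.~Katsura \cite{FK1,FK2}. The Fourier argument for normalizers is the
usual one for crossed products by outer actions. The trace of the
logarithm is the determinant of P.~de la Harpe and G.~Skandalis
\cite{HS}. The exchange of limits in \S\ref{ss:order} is Grothendieck's
double limit property of the scalar product.

\section{Weyl algebra}\label{s:weyl}

\subsection{Subalgebras and projections}

We treat the two algebras at the same time. Let $\ra$ be either
$\rw(\Xi)$ or $\rn(\Xi)$. We set $\nm{T}\doteq\|T\|$ in the first case
and $\nm{T}\doteq\|T\|_2=\tau(T^*T)^{1/2}$ in the second. In both cases
\[
\|T\|_2\leq\nm{T}=\nm{T^*},\qquad
\nm{R_1TR_2}\leq\|R_1\|\,\nm{T}\,\|R_2\|.
\]
The linear combinations of the $W(\xi)$, called \emph{polynomials}, are
dense in $\ra$ for $\nm{\cdot}$, and the $\alpha_\xi$ and $\gamma_\chi$
are isometries. So \eqref{eq:alpha} implies
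\begin{equation}\label{eq:cont}
\xi\mapsto\alpha_\xi(T)\text{ is continuous for }\nm{\cdot}
\quad\forall\,T\in\ra .
\end{equation}

The $W(\xi)$ form an orthonormal basis of $L^2(\tau)$. Hence $T\in\ra$
is determined by its coefficients $\hat T(\xi)\doteq\tau(W(\xi)^*T)$,
the set $\supp T\doteq\{\xi\mid\hat T(\xi)\neq0\}$ is countable, and
\begin{equation}\label{eq:sep}
\nm{\lambda W(\xi)-\mu W(\eta)}\geq\sqrt2
\quad\text{if }\lambda,\mu\in\T\text{ and }\xi\neq\eta .
\end{equation}

If $E\subset\Xi$ is an additive subgroup, let $\ra_E$ be the
$C^*$-subalgebra, respectively the von Neumann subalgebra, generated by
the $W(\xi)$ with $\xi\in E$. It is stable under all $\alpha_\xi$ and
$\gamma_\chi$. The restriction of $\gamma_\chi$ to $\ra_E$ depends only
on $\chi|_E$. Since each character $k$ of $E$ extends to $\Xi$, we get
an automorphism $\gamma_k$ of $\ra_E$.

\begin{lemma}\label{lm:proj}
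There is a conditional expectation $\cp_E:\ra\to\ra_E$, contractive for
$\nm{\cdot}$, such that the coefficients of $\cp_ET$ are those of $T$ on
$E$ and are zero elsewhere. In particular
\begin{equation}\label{eq:supp}
\ra_E=\{T\in\ra\mid\supp T\subset E\},\qquad
\cp_E\cp_F=\cp_{E\cap F},\qquad \ra_E\cap\ra_F=\ra_{E\cap F}.
\end{equation}
\end{lemma}

\begin{proof}
For $\rn(\Xi)$ take the trace preserving conditional expectation, which
is the orthogonal projection in $L^2(\tau)$ onto the span of the
$W(\xi)$ with $\xi\in E$. It contracts the operator norm and sends
polynomials to polynomials supported in $E$. Hence it maps $\rw(\Xi)$
onto the corresponding $C^*$-subalgebra.
\end{proof}

\subsection{Translations at infinity}

The next two statements are the counterparts for $\ra$ of the
description of the projection morphisms and of the commutant theorem
in \cite{GI}.

\begin{proposition}\label{pr:infty}
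For $\xi\in\Xi$ and $T\in\ra$ we have, in the norm $\nm{\cdot}$,
\[
\cp_{\xi^\sigma}T=\lim_{r\to\infty}\frac1r\int_0^r\alpha_{s\xi}(T)\,\dd s .
\]
\end{proposition}

\begin{proof}
The means and $\cp_{\xi^\sigma}$ are contractions, so it suffices to
take $T=W(\eta)$. The mean of $\e^{\rmi s\sigma(\eta,\xi)}$ equals $1$
if $\eta\in\xi^\sigma$ and tends to zero otherwise.
\end{proof}

\begin{theorem}\label{th:com}
If $E\subset\Xi$ is a $\Q$-linear subspace, then the commutant of
$\ra_E$ in $\ra$ is $\ra_{E^\sigma}$. The center of $\ra_E$ is
$\ra_{E\cap E^\sigma}$.
\end{theorem}

\begin{proof}
By \eqref{eq:alpha} the algebra $\ra_{E^\sigma}$ commutes with $\ra_E$.
Conversely, let $T$ commute with $\ra_E$ and let $\xi\in E$. Then
$\alpha_{s\xi}(T)=T$ for rational $s$, hence for all real $s$ by
\eqref{eq:cont}. Proposition \ref{pr:infty} gives
$\supp T\subset\xi^\sigma$. This holds for each $\xi\in E$, so
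$\supp T\subset E^\sigma$. Now use \eqref{eq:supp}.
\end{proof}

The choice $E=\Xi$ shows that $\rn(\Xi)$ is a factor, so $\tau$ is its
only tracial state. Thus in both cases \emph{an isomorphism
$\ra\to\ra'$ preserves the trace and is isometric for $\nm{\cdot}$.}

\subsection{Countable subspaces and normalizers}

\begin{definition}
$\mbg_{\rm c}(\Xi)$ is the set of countable $\Q$-linear subspaces
$E\subset\Xi$ such that $E\cap E^\sigma=0$.
\end{definition}

The union of an increasing sequence in $\mbg_{\rm c}(\Xi)$ clearly
belongs to $\mbg_{\rm c}(\Xi)$. Moreover, \emph{each countable subset of
$\Xi$ is contained in some $E\in\mbg_{\rm c}(\Xi)$}. Indeed, let $E_0$
be its rational span. Given $E_n$, choose for each nonzero $\xi\in E_n$
a vector $\eta$ with $\sigma(\xi,\eta)\neq0$, and let $E_{n+1}$ be the
rational span of $E_n$ and of these vectors. Then $E=\bigcup_nE_n$ has
the required properties.

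\begin{proposition}\label{pr:norm}
Let $E\in\mbg_{\rm c}(\Xi)$.
\begin{enumerate}
\item If $u\in U(\ra)$ and $u\ra_Eu^*=\ra_E$, then there are
$v\in U(\ra_E)$ and a character $k$ of $E$ such that
$\Ad u=\Ad v\circ\gamma_k$ on $\ra_E$.
\item If $w\in U(\ra_E)$ and $\Ad w=\gamma_k$ on $\ra_E$ for some
character $k$ of $E$, then $w\in\T\,W(\zeta)$ for some $\zeta\in E$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem \ref{th:com} the center of $\ra_E$ is $\C$.

(1) Choose $\eta\in\supp u$ and set $u_1=uW(\eta)^*$ and $x=\cp_Eu_1$.
Then $u_1$ normalizes $\ra_E$, and $x\neq0$ because
$\tau(x)=\hat u(\eta)$. For $a\in\ra_E$ we apply $\cp_E$ to the identity
$u_1a=(u_1au_1^*)u_1$ and get
\begin{equation}\label{eq:intertw}
xa=u_1au_1^*\,x .
\end{equation}
So $u_1^*x$ commutes with $\ra_E$. Hence $x^*x=(u_1^*x)^*(u_1^*x)$
belongs to the center of $\ra_E$ and is a positive number. Therefore
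$v=x/\|x\|$ is an isometry, and it is unitary because $\tau$ is a
faithful trace. By \eqref{eq:intertw} we have $\Ad u_1=\Ad v$ on
$\ra_E$, so $\Ad u=\Ad v\circ\alpha_\eta$ there. Finally
$\alpha_\eta=\gamma_k$ with $k=\e^{\rmi\sigma(\cdot,\eta)}$.

(2) For $\eta\in E$ we have $wW(\eta)=k(\eta)W(\eta)w$, that is
$\alpha_{-\eta}(w)=k(\eta)w$. Choose $\zeta\in\supp w\subset E$ and
compare the coefficients at $\zeta$. We get
$k(\eta)=\e^{\rmi\sigma(\eta,\zeta)}$, so $\Ad w=\alpha_\zeta$ on
$\ra_E$. Thus $W(\zeta)^*w$ belongs to the center of $\ra_E$.
\end{proof}

\section{Isomorphisms}\label{s:iso}

In this section $\Phi:\ra\to\ra'$ is an isomorphism, either of
$\rw(\Xi)$ onto $\rw(\Xi')$ or of $\rn(\Xi)$ onto $\rn(\Xi')$. For
$u\in U(\ra')$ and $\eta\in\Xi'$ we set
\[
d(u,\eta)\doteq\min_{\lambda\in\T}\nm{u-\lambda W'(\eta)} .
\]

\subsection{The image of a Weyl operator}

\begin{lemma}\label{lm:match}
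For each countable set $C\subset\Xi$ there are $E\in\mbg_{\rm c}(\Xi)$
and $E'\in\mbg_{\rm c}(\Xi')$ such that $C\subset E$ and
$\Phi(\ra_E)=\ra'_{E'}$.
\end{lemma}

\begin{proof}
Supports are countable. So we may choose inductively increasing
sequences $E_n\in\mbg_{\rm c}(\Xi)$ and $E_n'\in\mbg_{\rm c}(\Xi')$,
with $C\subset E_0$, such that
\[
\supp\Phi(W(\xi))\subset E_n'\quad\forall\xi\in E_n,\qquad
\supp\Phi^{-1}(W'(\eta))\subset E_{n+1}\quad\forall\eta\in E_n' .
\]
Let $E$ and $E'$ be their unions. By \eqref{eq:supp} we have
$\Phi(\ra_E)\subset\ra'_{E'}$ and $\Phi^{-1}(\ra'_{E'})\subset\ra_E$.
\end{proof}

\begin{proposition}\label{pr:key}
$\displaystyle\lim_{\xi\to0}\ \inf_{\eta\in\Xi'}d(\Phi(W(\xi)),\eta)=0$.
\end{proposition}

\begin{proof}
Let $F\in\mbg(\Xi)$, let $\xi_n\to0$ in $F$, and let $\varepsilon>0$.
Choose $E,E'$ as in Lemma \ref{lm:match} with $\xi_n\in E$ for all $n$.
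Since $E'$ is countable, $U\doteq U(\ra'_{E'})$ is a Polish group for
the metric defined by $\nm{\cdot}$. The group $K$ of characters of $E'$
is compact and metrizable for pointwise convergence. It acts on $U$ by
the isometries $\gamma_k$, and $k\mapsto\gamma_k(a)$ is continuous for
each $a\in\ra'_{E'}$, as one sees first for polynomials. Therefore
$F\times U\times K$ with the product
\[
(\xi,v,k)(\xi_1,v_1,k_1)=(\xi+\xi_1,\,v\gamma_k(v_1),\,kk_1)
\]
is a Polish group. Consider its subset
\[
\cg\doteq\big\{(\xi,v,k)\ \big|\
\Phi\alpha_\xi\Phi^{-1}(a)=v\gamma_k(a)v^*\quad\forall a\in\ra'_{E'}\big\}.
\]
The maps $\xi\mapsto\Phi\alpha_\xi\Phi^{-1}$ and
$(v,k)\mapsto\Ad v\circ\gamma_k$ are homomorphisms into the automorphism
group of $\ra'_{E'}$, so $\cg$ is a subgroup. For fixed $a$ both sides
of the defining relation are continuous for $\nm{\cdot}$, the left one
by \eqref{eq:cont}. So $\cg$ is closed, hence Polish.

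For \emph{every} $\xi\in F$ the operator $W(\xi)$ normalizes $\ra_E$.
Thus $\Phi(W(\xi))$ normalizes $\ra'_{E'}$, and it implements
$\Phi\alpha_\xi\Phi^{-1}$. By Proposition \ref{pr:norm}(1) the
projection $\cg\to F$ is surjective, and by Theorem \ref{th:open} it is
open. The image of the open set
$\{(\xi,v,k)\in\cg\mid\nm{v-1}<\varepsilon\}$ is therefore a
neighborhood of zero in $F$. So for large $n$ there are $v_n,k_n$ such
that
\[
(\xi_n,v_n,k_n)\in\cg\quad\text{and}\quad\nm{v_n-1}<\varepsilon .
\]
Since $\xi_n\in E$, the unitary $w_n=v_n^*\Phi(W(\xi_n))$ belongs to
$\ra'_{E'}$, and $\Ad w_n=\gamma_{k_n}$ on this algebra. By Proposition
\ref{pr:norm}(2) we have $w_n\in\T\,W'(\zeta_n)$ for some
$\zeta_n\in E'$. Hence
\[
d(\Phi(W(\xi_n)),\zeta_n)\leq\nm{v_nw_n-w_n}<\varepsilon
\]
for all large $n$.
\end{proof}

\subsection{The linear part}\label{ss:lin}

\begin{theorem}\label{th:lin}
There is a unique $\R$-linear map $S:\Xi\to\Xi'$ such that
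\begin{equation}\label{eq:lin}
\lim_{\xi\to0}d(\Phi(W(\xi)),S\xi)=0 ,
\end{equation}
and this map is bijective. We call it the \emph{linear part} of $\Phi$.
\end{theorem}

\begin{proof}
Uniqueness follows from \eqref{eq:sep}. Let $D$ be the set of
$\xi\in\Xi$ for which there is $s(\xi)\in\Xi'$ with
$d(\Phi(W(\xi)),s(\xi))<1/4$. The vector $s(\xi)$ is unique by
\eqref{eq:sep}. By Proposition \ref{pr:key}, $D\cap F$ is a neighborhood
of zero in each $F\in\mbg(\Xi)$ and $d(\Phi(W(\xi)),s(\xi))\to0$ as
$\xi\to0$.

If $\xi,\eta,\xi+\eta\in D$, then \eqref{eq:ccr} gives
$d(\Phi(W(\xi+\eta)),s(\xi)+s(\eta))<1/2$. Since $1/4+1/2<\sqrt2$ we get
$s(\xi+\eta)=s(\xi)+s(\eta)$. By Lemma \ref{lm:local} there is an
additive map $S:\Xi\to\Xi'$ which coincides with $s$ near zero in each
$F\in\mbg(\Xi)$. It satisfies \eqref{eq:lin}.

We show that $S$ is $\R$-linear. Fix $\eta\in\Xi'$ and $F\in\mbg(\Xi)$,
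and consider the additive function $f(\xi)=\sigma'(\eta,S\xi)$ on $F$.
By \eqref{eq:alpha}
\[
\nm{\Phi\alpha_\xi\Phi^{-1}(W'(\eta))-\e^{\rmi f(\xi)}W'(\eta)}
\leq2\,d(\Phi(W(\xi)),S\xi).
\]
From \eqref{eq:cont} and \eqref{eq:lin} we deduce that
$\e^{\rmi f(\xi)}\to1$ as $\xi\to0$. So $\e^{\rmi f}$ is a continuous
character of $F$ and equals $\e^{\rmi l}$ for a linear form $l$. The
additive function $f-l$ maps the divisible group $F$ into $2\pi\Z$,
hence it is zero. Thus $\sigma'(\eta,S\xi)$ is $\R$-linear in $\xi$ for
each $\eta$. As $\sigma'$ is non-degenerate, $S$ is $\R$-linear.

Finally, let $S_1$ be the linear map attached in the same way to
$\Phi^{-1}$. Since $\Phi^{-1}$ is isometric,
\[
d(W(\xi),S_1S\xi)\leq
d(\Phi(W(\xi)),S\xi)+d(\Phi^{-1}(W'(S\xi)),S_1S\xi)\to0
\quad\text{as }\xi\to0 .
\]
By \eqref{eq:sep} we get $S_1S=1$, and by symmetry $SS_1=1$.
\end{proof}

This proves the assertion on dimensions in Theorem \ref{th:factor}. We
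now set
\[
c(\xi)\doteq\Phi(W(\xi))\,W'(S\xi)^*,\qquad
\theta(\xi,\eta)\doteq\sigma'(S\xi,S\eta)-\sigma(\xi,\eta).
\]
Relation \eqref{eq:lin} says that the distance from $c(\xi)$ to $\T$
tends to zero as $\xi\to0$. We have
\[
c(\xi)\,\alpha'_{S\xi}(c(\eta))
=\Phi\big(W(\xi)W(\eta)\big)\,\big(W'(S\xi)W'(S\eta)\big)^*.
\]
Hence \eqref{eq:ccr} gives the first of the next two relations, and the
second follows by exchanging $\xi$ and $\eta$:
\begin{align}
c(\xi)\,\alpha'_{S\xi}(c(\eta))
&=\e^{\frac{\rmi}{2}\theta(\xi,\eta)}\,c(\xi+\eta),\label{eq:coc}\\
c(\xi)\,\alpha'_{S\xi}(c(\eta))
&=\e^{\rmi\theta(\xi,\eta)}\,c(\eta)\,\alpha'_{S\eta}(c(\xi)).
\label{eq:comm}
\end{align}
Note that \eqref{eq:comm} remains true if $c(\xi)$ and $c(\eta)$ are
multiplied by arbitrary scalars.

\subsection{The symplectic form}\label{ss:sympl}

\begin{proof}[Proof of Theorem \ref{th:main}]
Now $\ra=\rw(\Xi)$ and $\nm{\cdot}$ is the operator norm. We use the
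\emph{normalized} unitaries of \S\ref{ss:log}. Their set is stable under
the $\alpha'_\eta$, because these preserve the trace. Let $D_1$ be the
set of $\xi$ such that
\[
c(\xi)=\chi_0(\xi)\,b_0(\xi)\quad\text{with }\chi_0(\xi)\in\T
\text{ and } b_0(\xi)\text{ normalized}.
\]
By Lemma \ref{lm:log}(1) this decomposition is unique. By \eqref{eq:lin}
and Lemma \ref{lm:log}(2), $D_1\cap F$ is a neighborhood of zero in each
$F\in\mbg(\Xi)$ and $b_0(\xi)\to1$ as $\xi\to0$.

If $\xi,\eta\in D_1$, then \eqref{eq:comm} holds with $b_0$ in place of
$c$, and Lemma \ref{lm:log}(1) gives $\e^{\rmi\theta(\xi,\eta)}=1$. So
for arbitrary $\xi,\eta$ we have $t^2\theta(\xi,\eta)\in2\pi\Z$ for all
small real $t$. Hence $\theta=0$, which means that $S$ is symplectic.

If $\xi,\eta,\xi+\eta\in D_1$, then \eqref{eq:coc} and Lemma
\ref{lm:log}(1) now give $\chi_0(\xi+\eta)=\chi_0(\xi)\chi_0(\eta)$. By
Lemma \ref{lm:local} there is a character $\chi$ of $\Xi$ equal to
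$\chi_0$ near zero in each $F\in\mbg(\Xi)$. Set $b=\bar\chi c$. Both
relations \eqref{eq:main} hold, and $b(\eta)\to1$ as $\eta\to0$. Since
\[
\|b(\xi+\eta)-b(\xi)\|=\|b(\eta)-1\|,
\]
the map $b$ is norm continuous. Conversely, \eqref{eq:main} with a norm
continuous $b$ implies \eqref{eq:lin}, so $S$ is unique.
\end{proof}

\subsection{Consequences}\label{ss:cons}

\begin{proof}[Proof of Corollary \ref{co:spatial}]
The operators $\bar\chi(\xi)\Phi(W(\xi))=b(\xi)W(S\xi)$ satisfy
\eqref{eq:ccr} and depend strongly continuously on $\xi$. They generate
$\rw(\Xi)$, so they act irreducibly. By the Stone--von Neumann theorem
they are equal to $UW(\xi)U^*$ for some unitary $U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:frechet}]
If $\xi_n\to0$ and $S\xi_n\to\zeta$ in the Fr\'echet topologies, then
$\sigma'(\zeta,S\eta)=\lim\sigma(\xi_n,\eta)=0$ for all $\eta$. So
$\zeta=0$, and the closed graph theorem applies to $S$ and in the same
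way to $S^{-1}$. The Schwartz space is not normable, whence the example.
\end{proof}

\begin{example}\label{ex:cocycle}
Let $\Xi=\R^2$, with position and momentum operators $q,p$ on $L^2(\R)$,
and let $f(x)=\sum_{k\geq1}\sin(2^{-k}x)$. For each $y$ the function
$f(\cdot+y)-f$ is a uniformly convergent trigonometric series. Hence
$\Phi=\Ad\e^{\rmi f(q)}$ is an automorphism of $\rw(\Xi)$, and its
linear part is the identity.

Assume that $\Phi=\Ad u\circ\gamma_\chi$ with $u\in U(\rw(\Xi))$. Then
$\gamma_\chi$ is unitarily implemented, so $\chi$ is continuous and
$\gamma_\chi$ is inner. By irreducibility $\e^{\rmi f(q)}\in\rw(\Xi)$,
so $\e^{\rmi f}$ is almost periodic. By Bohr's theorem on the argument,
$f$ is the sum of a linear function and of an almost periodic one. The
Fourier coefficients of the latter at the points $2^{-k}$ would all have
modulus $1/2$, which contradicts Bessel's inequality.
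\end{example}

\section{Opposite algebras}\label{s:opp}

\subsection{Nuclearity and hyperfiniteness}\label{ss:amen}

If $E\subset\Xi$ is a finitely generated subgroup, then $\rw(\Xi)_E$ is
a quotient of a noncommutative torus, hence it is nuclear. By passing to
directed unions we see that $\rw(\Xi)_E$ is nuclear for each subgroup
$E$, including $E=\Xi$.

A finite subset of $\rn(\Xi)$ is contained in $\rn(\Xi)_E$ for some
nonzero $E\in\mbg_{\rm c}(\Xi)$. By Theorem \ref{th:com} this is a
II$_1$ factor with separable predual. It is the weak closure of a
nuclear algebra, so it is injective, and it is hyperfinite by Connes'
theorem \cite{Co2}. This completes the proof of Theorem \ref{th:factor}.

In the opposite algebra the operators $W(\xi)$ satisfy \eqref{eq:ccr}
with $-\sigma$ in place of $\sigma$, and $\tau$ is unchanged. Thus
\begin{equation}\label{eq:op}
\rw(\Xi,\sigma)^{\rm op}\simeq\rw(\Xi,-\sigma),\qquad
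\rn(\Xi,\sigma)^{\rm op}\simeq\rn(\Xi,-\sigma).
\end{equation}

\subsection{The space $\Omega$}\label{ss:order}

The \emph{indices} of $x=\sum_ix_ie_i\in\Omega$ are the $i$ with
$x_i\neq0$. We set $\ell(x)=\sum_ix_i$ and $\|x\|_1=\sum_i|x_i|$. By
\eqref{eq:omega}
\begin{equation}\label{eq:ell}
\sigma(x,y)=\ell(x)\ell(y)\quad
\text{if all the indices of $x$ precede all those of $y$.}
\end{equation}
If $x\neq0$, let $i$ be its least index and let $j$ be larger than all
its indices. Then
$\sigma(x,e_i+e_j)=-(\ell(x)-x_i)+\ell(x)=x_i\neq0$. So $\Omega$ is a
symplectic space.

\begin{proof}[Proof of Theorem \ref{th:opp}]
An isomorphism of Weyl algebras preserves the trace, so it extends to
the weak closures. By \eqref{eq:op} it therefore suffices to show that
there is no isomorphism $\Phi:\rn(\Omega,-\sigma)\to\rn(\Omega,\sigma)$.
Assume that there is one. Let $S,c,\theta$ be as in \S\ref{ss:lin}, and
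write $\alpha$ for the translations of $\rn(\Omega,\sigma)$. Here
\[
\theta(\xi,\eta)=\sigma(S\xi,S\eta)+\sigma(\xi,\eta).
\]

By \eqref{eq:lin}, for each $i<\omega_1$ there is a rational number
$t_i\in(0,1]$ such that $\|t_iSe_i\|_1\leq1$ and such that $c(t_ie_i)$
is at distance at most $1/4$ from $\T$ in the trace norm. There is an
uncountable set $I$ on which $t_i$ has a constant value $t$. By Theorem
\ref{th:delta} we may also assume that the set of indices of $Se_i$ is
$A\cup B_i$ for $i\in I$, where $A$ is finite and the $B_i$ are finite,
pairwise disjoint, and disjoint from $A$.

An ordinal $\beta<\omega_1$ has countably many predecessors, so only
countably many $B_i$ contain an element $\leq\beta$. Hence we may choose
inductively $i_1<i_2<\cdots$ in $I$ such that each element of $B_{i_k}$
is larger than all the elements of
$A\cup B_{i_1}\cup\dots\cup B_{i_{k-1}}$. We set
\[
f_k=tSe_{i_k}=r_k+g_k ,
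\]
where the indices of $r_k$ are in $A$ and those of $g_k$ are in
$B_{i_k}$. Let $b_k\in\T\,c(te_{i_k})$ satisfy $\|b_k-1\|_2\leq1/4$, and
let $a_k=\alpha_{-f_k}(b_k)$.

After passing to a subsequence we may assume that $r_k$ converges in the
finite dimensional space spanned by the $e_i$ with $i\in A$, that
$\ell(g_k)\to m\in[-1,1]$, and that $a_k\to a$ and $b_k\to b$ weakly in
$L^2(\tau)$. For $k<l$ set $\theta_{kl}=\theta(te_{i_k},te_{i_l})$. By
\eqref{eq:omega} and \eqref{eq:ell}
\[
\theta_{kl}=\sigma(r_k,r_l)+\ell(r_k)\ell(g_l)-\ell(g_k)\ell(r_l)
+\ell(g_k)\ell(g_l)+t^2 .
\]
Therefore $\lim_k\lim_l\theta_{kl}=m^2+t^2$.

Relation \eqref{eq:comm} reads
$b_k\,\alpha_{f_k}(b_l)=\e^{\rmi\theta_{kl}}\,b_l\,\alpha_{f_l}(b_k)$.
We take the trace and use its invariance under translations:
\[
\tau(a_kb_l)=\e^{\rmi\theta_{kl}}\,\tau(a_lb_k)\qquad(k<l).
\]
The form $(x,y)\mapsto\tau(xy)$ is a bounded bilinear form on
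$L^2(\tau)$, hence it is weakly continuous in each variable. Letting
first $l\to\infty$ and then $k\to\infty$ we get
\[
\tau(ab)=\e^{\rmi(m^2+t^2)}\,\tau(ab).
\]
But $|\tau(a_kb_l)-1|\leq\|a_k-1\|_2+\|b_l-1\|_2\leq1/2$, so
$\tau(ab)\neq0$. Thus $m^2+t^2\in2\pi\Z$. This is impossible because
$0<m^2+t^2\leq2$.
\end{proof}

\appendix

\section{Auxiliary facts}

\subsection{Two classical theorems}

A Polish group is a separable and completely metrizable topological
group. For the next statements see \cite[Th.\ 1.2.6]{BK} and
\cite[Ch.\ II, \S1]{Ku}.

\begin{theorem}\label{th:open}
A continuous surjective homomorphism between Polish groups is open.
\end{theorem}

\begin{theorem}\label{th:delta}
If $\{A_i\}_{i\in I}$ is a family of finite sets and $I$ is uncountable,
then there are an uncountable $J\subset I$ and a finite set $A$ such
that $A_i\cap A_j=A$ for all distinct $i,j\in J$.
\end{theorem}

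\subsection{Local homomorphisms}

\begin{lemma}\label{lm:local}
Let $G$ be an abelian group and let $D\subset\Xi$ be such that $D\cap F$
is a neighborhood of zero in each $F\in\mbg(\Xi)$. Assume that
$s:D\to G$ satisfies $s(\xi+\eta)=s(\xi)+s(\eta)$ whenever
$\xi,\eta,\xi+\eta\in D$. Then there is a homomorphism $S:\Xi\to G$
equal to $s$ near zero in each $F\in\mbg(\Xi)$.
\end{lemma}

\begin{proof}
If the segment $[0,\xi]$ is contained in $D$, then $s(\xi)=n\,s(\xi/n)$
for all $n\geq1$ by induction. Hence for any $\xi$ and large $n,m$ we
have $n\,s(\xi/n)=nm\,s(\xi/nm)=m\,s(\xi/m)$. Let $S\xi$ be this common
value. Then $S$ is additive, and $S=s$ on each convex neighborhood of
zero in $F$ which is contained in $D$.
\end{proof}

\subsection{Trace of the logarithm}\label{ss:log}

Let $\rc$ be a unital $C^*$-algebra with a tracial state $\tau$. If
$v\in U(\rc)$ and $\|v-1\|<1$, let $\log v$ be the principal logarithm
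and $\Delta(v)\doteq-\rmi\tau(\log v)\in\R$. We say that $v$ is
\emph{normalized} if $\|v-1\|<1/8$ and $\Delta(v)=0$.

\begin{lemma}\label{lm:log}
{\rm(1)} If $v_1,\dots,v_4$ are normalized, $\lambda\in\T$, and
$v_1v_2=\lambda v_3v_4$, then $\lambda=1$.

{\rm(2)} If $v$ is close enough to $1$, then $\e^{-\rmi\Delta(v)}v$ is
normalized, and it tends to $1$ as $v\to1$.
\end{lemma}

\begin{proof}
We first show, as in \cite{HS}, that
\begin{equation}\label{eq:add}
\Delta(uv)=\Delta(u)+\Delta(v)\quad\text{if }\|u-1\|<1/2
\text{ and }\|v-1\|<1/2 .
\end{equation}
The path $g_t=\e^{t\log u}\e^{t\log v}$, $0\leq t\leq1$, satisfies
$\|g_t-1\|<1$. We differentiate the series
$\log g_t=-\sum_{n\geq1}(1-g_t)^n/n$ and use the trace property:
\[
\frac{\dd}{\dd t}\tau(\log g_t)=\tau(g_t^{-1}\dot g_t)
=\tau(\log u)+\tau(\log v).
\]
Integration gives \eqref{eq:add}. In (1) we have $|\lambda-1|<1/2$ and
$\|v_3v_4-1\|<1/4$. So \eqref{eq:add} gives
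$0=\Delta(v_1v_2)=\Delta(\lambda)+\Delta(v_3v_4)=\Delta(\lambda)$, hence
$\lambda=1$. Assertion (2) follows from \eqref{eq:add} and from the
continuity of $\Delta$.
\end{proof}

\end{document}
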